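# Non-degeneration of the Hodge to de Rham spectral sequence for Shimura varieties of good reduction

Claude

*Autonomous unpublished manuscript*

**ABSTRACT.** We show that the Hodge to de Rham spectral sequence of the special fibre of a projective integral canonical model need not degenerate. At all sufficiently small levels, global differential forms that are not closed exist on Shimura varieties of hermitian spaces of signature $(a,b)$, $a\ge b\ge 2$, modulo every unramified prime $p\le a$. They also exist modulo $2$ on symplectic and hermitian orthogonal Shimura varieties whose non-compact factors have rank at least $2$. For every prime $p$, degeneration fails for all high fibre powers of an abelian scheme over a smooth projective base, provided the Hodge line bundle is big. This applies to every projective Shimura variety of Hodge type of positive dimension, at every hyperspecial prime.

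**MSC 2020**: 11G18, 14F40, 14G17, 14G35, 14K25, 20G05.

**Key Words**: Shimura varieties, integral models, de Rham cohomology, abelian schemes, theta functions, and modular representations.

## 1. Introduction

The goal of this paper is to show that good reduction of a Shimura variety does not force its Hodge theory to survive modulo $p$. We first recall the problem. Let $p$ be a prime, let $k$ be an algebraic closure of $\mathbf F_p$, and let $W(k)$ be its ring of Witt vectors. We say that *degeneration holds* for a smooth projective $k$-scheme $X$ if the spectral sequence
$$E_1^{j,i}=H^i(X,\Omega^j_X)\Rightarrow H^{i+j}_{\rm dR}(X/k)$$
degenerates at $E_1$.

Suppose that $X$ lifts to $W_2(k)$. Deligne and Illusie [4] proved that degeneration holds if $\dim X\le p$, and that global forms of degree less than $p$ are always closed. They asked what happens in larger dimensions. Petrov [17] answered this by constructing liftable varieties of dimension $p+1$ for which degeneration fails. His varieties approximate the classifying stack of a specially chosen finite flat group scheme.

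Shimura varieties of Hodge type have smooth *integral canonical models* at hyperspecial primes (see [12], [21], [11], and [10]; the hermitian orthogonal PEL case with $p=2$ is due to Vasiu [23]). Thus their special fibres lift to $W(k)$. Degeneration is a basic tool in the study of their cohomology when $p$ is large (see, for instance, [13]). One might hope that their group theoretic structure makes the restriction on $p$ unnecessary. We prove that it does not.

**1.1. Standard situations.** Let $E$ be a CM field unramified at $p$, with maximal totally real subfield $F$. Let $V$ be a finite dimensional $E$-vector space with a symplectic form $\psi:V\times V\to\mathbf Q$ such that $\psi(ex,y)=\psi(x,\bar ey)$ for $e\in E$. Let $\tilde G$ be the $\mathbf Q$-group of $E$-linear similitudes of $\psi$. We consider injective maps of Shimura pairs
$$(G,\mathcal X)\hookrightarrow(\tilde G,\tilde{\mathcal X})\hookrightarrow(\mathbf{GSp}(V,\psi),\mathcal S).$$
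For each real place $\tau$ of $F$ we choose an embedding $\sigma=\sigma(\tau):E\to\mathbf C$ above it. Let $V_\sigma:=V\otimes_{E,\sigma}\mathbf C$. We call $\tau$ *indefinite* if both Hodge components $V_\sigma^{-1,0}$ and $V_\sigma^{0,-1}$ are non-zero. We speak of a *standard situation* if the following four properties hold:

**(i)** we are given an $O_E$-lattice $L$ of $V$ such that $\psi$ is integral on $L$ and perfect on $L_{(p)}:=L\otimes\mathbf Z_{(p)}$;

**(ii)** the closure of $G$ in $\mathbf{GL}_{L_{(p)}}$ is a reductive group scheme;

**(iii)** there are $t\ge1$ indefinite places, and at each of them the two Hodge components have the same pair of dimensions $(a,b)$;

**(iv)** we have $G^{\rm der}_{\mathbf C}=\prod_\tau G_\tau$, and we are in one of the following cases:

- **(A)** each $G_\tau$ is $\mathbf{SL}(V_\sigma)$, $a\ge p$, and $b\ge2$;
- **(C)** each $G_\tau$ is a symplectic group $\mathbf{Sp}(V_\sigma)$, $a=b\ge2$, and $p=2$;
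- **(D)** each $G_\tau$ is a special orthogonal group $\mathbf{SO}(V_\sigma)$, $a=b\ge4$, and $p=2$.

The non-compact real factors are $\mathbf{SU}(a,b)$, $\mathbf{Sp}_{2b}(\mathbf R)$, and $\mathbf{SO}^*(2b)$ (respectively). Let $N:=\dim_{\mathbf C}\mathcal X$. We define $q$ to be $N-tp$, $N-t$, and $N-2t$ (respectively).

Let $H$ be a neat compact open subgroup of $G(\mathbf A_f^{(p)})$ that preserves $L$. Let $\mathcal N_H$ be the pull-back to $W(k)$ of the integral canonical model whose level is $H$ away from $p$ and the stabilizer of $L$ at $p$. It is projective if some place of $F$ is definite (cf. [22]). Subsection 5.2 gives such examples in all three cases.

We prove two theorems. The first is valid for every $p$ and does not need a standard situation.

**1.2. Basic Theorem.** *Let $S$ be a smooth, connected, projective $k$-scheme of positive dimension. Let $A\to S$ be an abelian scheme such that $\det({\rm Lie}(A/S))^{-1}$ is big. Then degeneration fails for the fibre power $A^m=A\times_S\cdots\times_SA$ for all sufficiently large $m$.*

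The Hodge line bundle of an integral canonical model of Hodge type is ample. So for every projective such model of positive relative dimension, degeneration fails for the special fibres of all but finitely many of its Kuga varieties, that is, the fibre powers of the universal abelian scheme. The second theorem concerns the Shimura varieties themselves.

**1.3. Main Theorem.** *In a standard situation, the following hold for all sufficiently small $H$.*

**(a)** *On each connected component $S$ of $\mathcal N_{H,k}$, the sheaf $\Omega^q_S$ contains an ample invertible subsheaf, and some global section of this subsheaf is not closed.*

**(b)** *Suppose that $\mathcal N_H$ is projective. Then degeneration fails for each such $S$, and the de Rham complex of $S$ is not decomposable in the sense of [4]. Moreover, $H^1(\mathcal N_H,\Omega^q)$ has non-zero $p$-torsion, and $h^0(\Omega^q)$ is larger on the special fibre than on the generic fibre.*

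For $t=1$ and $(a,b)=(p,2)$ we have $q=p$, the smallest degree allowed by [4]. In case (C) with $t=1$ and $b=2$ we get threefolds in characteristic $2$, the smallest dimension allowed by [4]. Part (a) applies to the models of [23] of type $\mathbf{SO}^*(2b)$, $b\ge4$, whose PEL algebra is a quaternion algebra.

The Main Theorem is not a classification. It says nothing about ball quotients or about odd primes in cases (C) and (D). For non-projective models we make no assertion about compactifications.

The proof uses subbundles of $\Omega^q$ that exist only in characteristic $p$. Their weights are just large enough for derivatives of theta functions to give them many sections. In characteristic zero, the construction of automorphic and differential forms from theta functions is classical (see Shimura [20] and Anderson [1]). Differential operators that exist only modulo $p$ are studied systematically by Ortiz [16]. The Basic Theorem rests on the Steinberg representation and on Katz's formula [9] for the $p$-curvature.

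Section 2 contains the representation theory we need. The Basic Theorem is proved in Section 3. Section 4 studies theta functions on integral models, and Section 5 applies them to the Main Theorem.

## 2. Representations

We write $\Gamma^iQ$ for the bundle of symmetric tensors in $Q^{\otimes i}$, and $M^{(1)}$ for the Frobenius twist of a representation $M$.

Let $M$ be the standard representation of $\mathbf{GL}_{n,k}$, where $n\ge 2$. Let ${\rm St}$ be the simple representation of highest weight $\lambda_0:=(p-1)(n-1,n-2,\ldots,0)$.

**2.1. Lemma.** *For each $i\ge1$ there exist integers $c$ and $m$ such that ${\rm St}\otimes(M^{(1)})^{\otimes i}\otimes\det^c$ is a direct summand of $M^{\otimes m}$.*

*Proof:* Both ${\rm St}$ and ${\rm St}\otimes M^{(1)}$ are simple Weyl modules, cf. [7, II.3.17 to II.3.19]. Their highest weights $\lambda_0$ and $\lambda_0+(p,0,\ldots,0)$ are partitions with distinct parts.

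We check that a simple Weyl module whose highest weight $\lambda$ has distinct parts is a direct summand of $M^{\otimes|\lambda|}$. The $\lambda$-weight space of this tensor power is the permutation module attached to $\lambda$. Its Specht submodule consists of highest weight vectors. As $\lambda$ is $p$-regular, the standard bilinear form is non-zero on the Specht module, cf. [6, Thm. 11.1]. Two vectors that pair non-trivially generate copies $M_1$ and $M_2$ of the simple Weyl module. The form satisfies $\langle gx,y\rangle=\langle x,{}^tgy\rangle$. Hence $M_2^\perp$ is a subrepresentation that does not contain $M_1$, and so it is a complement of $M_1$.

Coevaluation and evaluation exhibit ${\rm St}$ as a direct summand of ${\rm St}\otimes{\rm St}^\vee\otimes{\rm St}$, and ${\rm St}^\vee$ is a determinant twist of ${\rm St}$. Thus a determinant twist of ${\rm St}$ is a direct summand of every odd tensor power of ${\rm St}$. Choose $\epsilon\in\{0,1\}$ with $i+\epsilon$ odd. The required representation is then a direct summand of $({\rm St}\otimes M^{(1)})^{\otimes i}\otimes{\rm St}^{\otimes\epsilon}$. $\square$

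**2.2. Lemma.** *Let $P$ and $Q$ be vector bundles of ranks $a$ and $b$ on a $k$-scheme.*

**(a)** *If $a\ge p$ and $b\ge2$, then $\Lambda^p(P\otimes Q)$ has a non-zero subbundle that is a quotient of*
$$\det P\otimes(\det Q)^{p-1}\otimes(P^\vee)^{\otimes(a-p)}\otimes({\rm Sym}^{p-1}Q^\vee)^{\otimes(b-2)}\otimes{\rm Sym}^{p-2}Q^\vee.$$

**(b)** *If $p=2$ and $b\ge2$, then $\Gamma^2Q$ has a non-zero subbundle that is a quotient of $\det Q\otimes(Q^\vee)^{\otimes(b-2)}$.*

**(c)** *If $p=2$ and $b\ge4$, then $\Lambda^2(\Lambda^2Q)$ has a non-zero subbundle that is a quotient of $\det Q\otimes(Q^\vee)^{\otimes(b-4)}$.*

*Proof:* Contraction makes $\Lambda^iQ$ a quotient of $\det Q\otimes(Q^\vee)^{\otimes(b-i)}$, and similarly for $P$.

We prove (a). Let $\bar Q$ be the quotient of the symmetric algebra of $Q$ by the ideal generated by the $p$-th powers of sections of $Q$. If $y_1,\ldots,y_b$ is a local basis of $Q$, then the monomials $y^\alpha$ with all $\alpha_i<p$ form a basis of $\bar Q$. Its component of top degree $b(p-1)$ is $(\det Q)^{p-1}$. Its component $\bar Q_p$ of degree $p$ is non-zero because $b\ge2$.

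The bundle $Q^\vee$ acts on $\bar Q$ by derivations. Each basis monomial is a unit multiple of a derivative of $(y_1\cdots y_b)^{p-1}$. Since $b(p-1)-p=(b-2)(p-1)+(p-2)$, we get a surjection
$$(\det Q)^{p-1}\otimes({\rm Sym}^{p-1}Q^\vee)^{\otimes(b-2)}\otimes{\rm Sym}^{p-2}Q^\vee\twoheadrightarrow\bar Q_p.$$
Symmetrization identifies $\bar Q_p$ with a subbundle of $\Gamma^pQ$, as it takes $y^\alpha$ to $\prod_i\alpha_i!$ times a standard basis element.

Finally, we map $\Lambda^pP\otimes\Gamma^pQ$ to $\Lambda^p(P\otimes Q)$ by
$$(x_1\wedge\cdots\wedge x_p)\otimes\sum z_1\otimes\cdots\otimes z_p\longmapsto\sum(x_1\otimes z_1)\wedge\cdots\wedge(x_p\otimes z_p).$$
The right side is alternating in the $x_i$ because the second tensor is symmetric. Distinct standard basis elements go to signed sums over disjoint, non-empty sets of basis elements. So $\Lambda^pP\otimes\bar Q_p$ is the required subbundle.

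For (b), we embed $\Lambda^2Q$ in $\Gamma^2Q$ by $x\wedge y\mapsto x\otimes y+y\otimes x$. For (c), we write $x_{ij}:=x_i\wedge x_j$ and embed $\Lambda^4Q$ in $\Lambda^2(\Lambda^2Q)$ by
$$x_1\wedge x_2\wedge x_3\wedge x_4\longmapsto x_{12}\wedge x_{34}+x_{13}\wedge x_{24}+x_{14}\wedge x_{23}.$$
Both formulas are alternating in characteristic $2$. Both maps are injective on fibres, as one sees on standard bases. $\square$

## 3. Proof of the Basic Theorem

Let $\pi:A\to S$ be as in Theorem 1.2, of relative dimension $g$. Let $\mathcal H:=H^1_{\rm dR}(A/S)$, with its Gauss–Manin connection and Hodge filtration. We write
$$\mathcal M:={\rm gr}\,\mathcal H=\mathfrak a\oplus\omega,$$
where $\mathfrak a:=R^1\pi_*\mathcal O_A$ has degree $0$ and $\omega:=\pi_*\Omega^1_{A/S}$ has degree $1$. The connection induces the Kodaira–Spencer map $\theta:\omega\to\mathfrak a\otimes\Omega^1_S$.

Each representation of $\mathbf{GL}_{2g,k}$, applied to $\mathcal H$, gives a filtered bundle $\mathcal V$ with connection. We also denote by $\theta$ the induced Higgs field on ${\rm gr}\,\mathcal V$.

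**3.1. Lemma.** *Suppose that degeneration holds for $X:=A^m$. Then each $s\in H^0(S,{\rm gr}^j(\mathcal H^{\otimes m}))$ with $\theta(s)=0$ is the image of a horizontal global section of ${\rm Fil}^j(\mathcal H^{\otimes m})$.*

*Proof:* Let $\mathcal E$ be a graded Higgs bundle on a smooth scheme, with Higgs field of degree $-1$. We consider the complex
$$C^j(\mathcal E):=[\mathcal E^j\to\mathcal E^{j-1}\otimes\Omega^1\to\mathcal E^{j-2}\otimes\Omega^2\to\cdots],$$
which starts in degree $0$. These complexes admit pull-backs and cup products. We have $C^j(\mathcal O)=\Omega^j[-j]$.

On $A$, the complex $C:=C^0(\pi^*\mathcal M^\vee)$ is $[\pi^*\mathfrak a^\vee\to\pi^*\omega^\vee\otimes\Omega^1_A]$. It sits in an exact sequence
$$0\to\pi^*(\omega^\vee\otimes\Omega^1_S)[-1]\to C\to\pi^*\mathfrak a^\vee\oplus\pi^*(\omega^\vee\otimes\omega)[-1]\to0.$$
The zero section of $A$ gives a splitting $R\pi_*C=C^0(\mathcal M^\vee)\oplus C'$. The long exact sequence shows that $C'$ has no cohomology in degrees $\le0$. It also identifies the first cohomology sheaf of $C'$ with the kernel of
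$$\mathcal End(\mathfrak a)\oplus\mathcal End(\omega)\to\mathcal Hom(\omega,\mathfrak a\otimes\Omega^1_S),\qquad(u,v)\mapsto\pm u\theta\pm\theta v.$$
For a suitable sign, $(1,\pm1)$ is a global section of this kernel. It therefore defines a class $\gamma\in\mathbf H^1(A,C)$. On each fibre of $\pi$, the class $\gamma$ is the identity tensor of $\mathcal M^\vee\otimes\mathcal M$, up to this sign on $\omega$.

We pull $\gamma$ back by the $m$ projections $X\to A$, take the cup product, and contract with $s$. The result is a class in
$$\mathbf H^m(X,C^j(\mathcal O_X))=H^{m-j}(X,\Omega^j_X).$$
Its image in the relative Hodge cohomology of $X/S$ is $\pm s$, viewed in the Künneth summand $\mathcal M^{\otimes m}$.

By degeneration, this class lifts to $\mathbf H^m(X,\Omega_X^{\ge j})$. The image of the lift in $H^0(S,{\rm Fil}^jH^m_{\rm dR}(X/S))$ is horizontal, because it comes from absolute de Rham cohomology. Up to sign, its Künneth component in $\mathcal H^{\otimes m}$ is the required section. $\square$

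**3.2. End of the proof.** If $m'\ge m$, then $A^m$ is a retract of $A^{m'}$. So it suffices to find one $m$ for which degeneration fails. We assume that it holds for all $m$ and derive a contradiction.

Let $\mathcal T:={\rm St}(\mathcal H)$, and let ${\rm Fr}$ be the absolute Frobenius of $S$. The representation $M^{(1)}$ gives ${\rm Fr}^*\mathcal H$ with its canonical connection. Its graded pieces have degrees $0$ and $p$, and its Higgs field is zero. The bundle $\det\mathcal H$ is trivial with its connection. Hence, by Lemma 2.1, the conclusion of Lemma 3.1 holds for
$$\mathcal T\otimes{\rm Fr}^*(\mathcal H^{\otimes i})\qquad\text{for all }i\ge1.$$

Let $K$ be the function field of $S$. Let $Z=\oplus_jZ^j$ be the kernel of $\theta$ on ${\rm gr}\,\mathcal T_K$, and let $z:=\dim_KZ$. We have $z>0$, as $Z$ contains the graded piece of lowest degree. We estimate in two ways the dimension of the $K^p$-vector space $\mathcal T_K^\nabla$ of horizontal vectors.

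Let $x\in Z^j$. As $\det\omega$ is big, some power $(\det\omega)^{i'}$ has a non-zero section $f$ that vanishes along the polar divisor of $x$. By antisymmetrization we view $f$ as a section of $\omega^{\otimes i}$, where $i:=gi'$. Then $x\otimes{\rm Fr}^*f$ is a regular section of ${\rm gr}^{j+pi}(\mathcal T\otimes{\rm Fr}^*\mathcal H^{\otimes i})$ that is killed by $\theta$. It is thus the image of a horizontal section $y$ of ${\rm Fil}^{j+pi}$.

Choose a $K$-linear form $\varphi$ on $\mathcal H_K^{\otimes i}$ with $\varphi(f)=1$. The form ${\rm Fr}^*\varphi$ is horizontal, and the filtration degrees of ${\rm Fr}^*\mathcal H^{\otimes i}$ are at most $pi$. Therefore $(1\otimes{\rm Fr}^*\varphi)(y)$ is a horizontal vector of ${\rm Fil}^j\mathcal T_K$ whose image in ${\rm gr}^j\mathcal T_K$ is $x$. This holds for all $j$ and $x$, so
$$\dim_{K^p}\mathcal T_K^\nabla\ge\dim_{K^p}Z=p^{\dim S}z.\tag{1}$$

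On the other hand, $K\otimes_{K^p}\mathcal T_K^\nabla$ injects into the kernel of the $p$-curvature, cf. [8, Sect. 5]. The conjugate filtration of $\mathcal H$ has subbundle ${\rm Fr}^*\mathfrak a$ and quotient ${\rm Fr}^*\omega$. By [9, Thm. 3.2], the $p$-curvature of $\mathcal H$ is the map from this quotient to this subbundle given by $\pm{\rm Fr}^*\theta$. After splitting the filtration over $K$, we can thus identify $\mathcal H_K$ and its $p$-curvature with ${\rm Fr}^*\mathcal M_K$ and $\pm{\rm Fr}^*\theta$. Both operators act on associated bundles through the Lie algebra of $\mathbf{GL}_{2g}$. So the kernel of the $p$-curvature of $\mathcal T_K$ has dimension $z$, and
$$\dim_{K^p}\mathcal T_K^\nabla\le z.\tag{2}$$
As $z>0$ and $\dim S>0$, the inequalities (1) and (2) contradict each other. $\square$

## 4. Basic theta properties

We now fix a standard situation. We identify an algebraic closure of $W(k)[1/p]$ with $\mathbf C$, compatibly with the reflex field.

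Let $\tilde{\mathcal N}_{\tilde H}$ be the integral canonical model of $(\tilde G,\tilde{\mathcal X})$ over $W(k)$, for a neat level $\tilde H$ away from $p$. It carries an abelian scheme $\pi:\mathcal A\to\tilde{\mathcal N}_{\tilde H}$ with an $O_E$-action and a polarization $\lambda$ of degree prime to $p$. If $H\subset\tilde H$, we have a finite morphism $\mathcal N_H\to\tilde{\mathcal N}_{\tilde H}$. We use the same letters for objects and their pull-backs.

**4.1. The tangent bundle.** Let $\mathcal D=\oplus_\sigma\mathcal D_\sigma$ be the first de Rham homology of $\mathcal A$, decomposed over all embeddings of $E$. Let $\mathcal F$ be the kernel of $\mathcal D\to{\rm Lie}(\mathcal A)$. For an indefinite place $\tau$ with $\sigma=\sigma(\tau)$, we define
$$P_\tau:={\rm Lie}(\mathcal A)_\sigma,\qquad Q_\tau:={\rm Lie}(\mathcal A)_{\bar\sigma},\qquad\delta_\tau:=(\det Q_\tau)^{-1}.$$
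The first two bundles have ranks $a$ and $b$. The polarization identifies $\mathcal F_\sigma$ with $Q_\tau^\vee$. Let $\delta:=\otimes_\tau\delta_\tau$. From now on, sums and products over $\tau$ run over the indefinite places.

We use two facts from the construction of $\mathcal N_H$ (see [11, Subsects. 1.5 and 2.3], and [10] for $p=2$).

- The de Rham tensors reduce the structure group of $\mathcal D$ to $G_{W(k)}$, and $\mathcal F$ is locally defined by a Hodge cocharacter of this group.
- The completed local rings of $\mathcal N_H$ are formally smooth quotients of those of the Siegel moduli scheme.

By the second fact, the Kodaira–Spencer map is injective on each tangent space. As the tensors are horizontal, it lands in the tangent space of the flag variety of $G$. By dimensions it is an isomorphism onto that space. Thus the tangent bundle of $\mathcal N_H$ is $\oplus_\tau T_\tau$, where
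$$T_\tau=P_\tau\otimes Q_\tau,\qquad T_\tau=\Gamma^2Q_\tau\otimes\mathcal C_\tau,\qquad T_\tau=\Lambda^2Q_\tau\otimes\mathcal C_\tau\tag{3}$$
in cases (A), (C), and (D) (respectively). Here $\mathcal C_\tau$ is attached to the similitude character of the form on $V_\sigma$ that defines $G_\tau$.

In the last two cases we use that the standard representation of $G_\tau$ has simple reduction. By 1.1 (ii), $L_\sigma$ is then homothetic to the standard lattice. So it carries a perfect alternating form in case (C) and a non-degenerate quadratic form in case (D). Formula (3) gives the tangent bundles of the corresponding Grassmannians of maximal isotropic subspaces.

**4.2. Lemma.** *The following three properties hold.*

**(a)** *A line bundle on $\mathcal N_H$ or $\tilde{\mathcal N}_{\tilde H}$ that is trivial over $\mathbf C$ is trivial on the special fibre.*

**(b)** *The line bundles attached to characters of $G$ or $\tilde G$ are trivial over $\mathbf C$.*

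**(c)** *Each torsor over $\tilde{\mathcal N}_{\tilde H,\mathbf C}$ under a finite cyclic group becomes trivial after shrinking $\tilde H$. In particular, so does each torsion line bundle.*

*Proof:* In (a), the bundle has a generator on the generic fibre over a finite extension $O$ of $W(k)$. The model is smooth over $O$. So near any given connected component of the special fibre, the divisor of this generator is a multiple of the divisor of a uniformizer. Rescaling gives a generator along that component.

The fundamental group of a complex connected component is a neat arithmetic group. As the Shimura pairs are of Hodge type, it lies in the derived group. Hence the bundles in (b) have connections with regular singularities and trivial monodromy, which proves (b).

We prove (c). The group $\tilde G^{\rm der}$ is the Weil restriction of the special unitary group of a hermitian form over $E$. This form has $a+b\ge4$ variables, and the real rank is at least $2$. For such a group the Margulis–Platonov conjecture holds and the congruence kernel is central, cf. [18, Ch. 9]. The congruence kernel is therefore dual to the metaplectic kernel. The latter is trivial because $\mathbf{SU}(a,b)$ is not topologically simply connected, cf. [19, Thms. 2 and 3].

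By strong approximation, the profinite fundamental group of a complex component is thus $K_p\times K^p$. Here $K_p$ is hyperspecial in $\tilde G^{\rm der}(\mathbf Q_p)$ and $K^p$ is compact open in $\tilde G^{\rm der}(\mathbf A_f^{(p)})$. The group $K_p$ is a product of groups of integral points of $\mathbf{SL}_{a+b}$ or of unramified $\mathbf{SU}_{a+b}$. These are topologically perfect since $a+b\ge4$. So every character of finite order factors through $K^p$. There are finitely many components, and (c) follows. $\square$

We have $\det\mathcal D_\sigma=\det P_\tau\otimes(\det Q_\tau)^{-1}$. At a definite place, each eigenbundle of ${\rm Lie}(\mathcal A)$ is zero or an eigenbundle of $\mathcal D$. So over $\mathbf C$ and over $k$ we have
$$\det P_\tau\simeq\delta_\tau^{-1},\qquad\det{\rm Lie}(\mathcal A)\simeq\delta^{-2},\qquad\mathcal C_\tau\simeq\mathcal O.\tag{4}$$
In particular, $\delta$ is ample on $\mathcal N_{H,k}$.

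**4.3. The theta bundle.** As $E$ is unramified at $p$, there are arbitrarily large integers $l$ prime to $p$ of the form $l=u+\bar u$ with $u\in O_E$. We fix one that is large enough for the proofs of Propositions 4.4 and 4.5. The bound depends only on $p$, on $\deg\lambda$, and on the relative dimension $g$ of $\mathcal A$.

Let $\mathcal P$ be the Poincaré bundle, and let
$$\mathcal L:=(1,\lambda\circ u)^*\mathcal P.$$
This is a symmetric, rigidified line bundle on $\mathcal A$ with polarization $l\lambda$. Its degree is prime to $p$, even if $p=2$.

We shrink $\tilde H$ so that the étale group scheme $J:={\rm Ker}(l\lambda)$ is constant. Let $\nu$ be its exponent. For $x\in J$, the lifts of $x$ to the theta group of $\mathcal L$ that are killed by $\nu$ form an étale $\mu_\nu$-torsor. By Lemma 4.2 (c) we can assume that all these torsors split over $\mathbf C$. By normality they split on the integral model over a finite extension $O$ of $W(k)$. We work over $O$, which does not change the special fibre.

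The theta group is now constant on each connected component. By Mumford's theory [14, Sects. 1 and 6], on such a component we have
$$\pi_*\mathcal L=U\otimes\Theta^{-1},\tag{5}$$
where $U$ is the constant Schrödinger representation and $\Theta$ is a line bundle.

Let $r_0$ be the rank of $U$. By [5, Ch. I, Thm. 5.1], the line bundle $(\det\pi_*\mathcal L)^2\otimes(\det{\rm Lie}(\mathcal A))^{-r_0}$ is torsion. By (4), $\Theta\otimes\delta^{-1}$ is therefore torsion over $\mathbf C$. We shrink $\tilde H$ once more and apply Lemma 4.2 (c) and the argument for (a). This gives
$$\Theta\simeq\delta\quad\text{on the special fibre.}\tag{6}$$
From now on $H\subset\tilde H$, and $S$ is a connected component of $\mathcal N_{H,k}$.

**4.4. Proposition.** *For each indefinite $\tau$, let $R_\tau$ be one of $P_\tau$ and $Q_\tau$, and let $0\le i_\tau\le p-1$. Then the vector bundle*
$$\delta\otimes\bigotimes_\tau{\rm Sym}^{i_\tau}R_\tau^\vee$$
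*on $S$ is generated by its global sections.*

*Proof:* We work first on the integral model. Let $\rho:\mathcal A^\natural\to\mathcal A$ be the universal vector extension. Its Lie algebra is $\mathcal D$.

The pull-back of $\mathcal P$ to the product of the universal vector extensions of $\mathcal A$ and $\mathcal A^\vee$ has a canonical relative connection. Its curvature is the invariant form given by de Rham duality (see [3, 10.2.7] and [2]). We get a connection $\nabla$ on $\rho^*\mathcal L$ with curvature $\pm l\psi$, where $\psi$ is the polarization form on $\mathcal D$.

Let $\mathcal D'$ be the sum of the eigenbundles of $\mathcal D$ that lie above the chosen $R_\tau$. No two of the corresponding embeddings of $E$ are complex conjugate, so $\mathcal D'$ is isotropic. Therefore the operators $\nabla_\xi$ along the invariant vector fields $\xi\in\mathcal D'$ commute.

Let $\xi\in\mathcal F$. It kills the functions pulled back from $\mathcal A$. So $\nabla_\xi(\rho^*s)=c_\xi\rho^*s$ for a function $c_\xi$ on $\mathcal A^\natural$ that does not depend on the local section $s$ of $\mathcal L$. In characteristic zero, a universal vector extension has only constant functions (cf. [2]). Compatibility of $\nabla$ with $[-1]$ shows that $c_\xi$ is odd. Thus $c_\xi=0$ on the generic fibre, and by flatness $c_\xi=0$.

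Let $i:=\sum_\tau i_\tau$. By the last two paragraphs, the expression
$$(\nabla_{\xi_1}\cdots\nabla_{\xi_i}\rho^*s)(0),\qquad s\in\pi_*\mathcal L,\quad\xi_1,\ldots,\xi_i\in\mathcal D',$$
is symmetric in the $\xi_j$ and depends only on their images in $\oplus_\tau R_\tau$. It defines a linear map
$$\pi_*\mathcal L\to\bigotimes_\tau({\rm Sym}^{i_\tau}R_\tau)^\vee=\bigotimes_\tau{\rm Sym}^{i_\tau}R_\tau^\vee.\tag{7}$$
The equality is given by differentiation, and it holds because each $i_\tau!$ is a unit.

We take $l\ge3t(p-1)$. On each geometric fibre, $\mathcal L$ is then a product of $t(p-1)$ very ample line bundles, so it separates jets of order $i$. If $s$ vanishes to order $i$ at the origin, then (7) takes $s$ to the component of multidegree $(i_\tau)$ of its leading form. Hence (7) is surjective. We conclude by (5) and (6). $\square$

Taking all $i_\tau=0$, we see that evaluation at the origin gives sections $U\to H^0(S,\delta)$ that generate $\delta$. Let $\vartheta:S\to\mathbf P(U)$ be the resulting morphism. The next result is an infinitesimal form of Mumford's theorem on theta constants [14]. We include a proof that is valid also for $p=2$.

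**4.5. Proposition.** *The morphism $\vartheta$ is unramified.*

*Proof:* Let $A$ be a closed fibre of $\mathcal A$. Let $M$ be a line bundle on $A$ that induces $\lambda$. We take $l>2\cdot3^{g-1}(M^g)$ and $l\ge4$.

We claim that no non-zero section of $\mathcal L^2$ on $A$ vanishes on all of $A[l]$. The set $A[l]$ is cut out by sections of $[l]^*M^3$, which is numerically $M^{3l^2}$. Suppose that a divisor of $\mathcal L^2$ contains $A[l]$. Intersecting it with $g-1$ general such sections gives a finite scheme containing $A[l]$. Thus
$$l^{2g}\le2l\,(3l^2)^{g-1}(M^g),$$
which contradicts the choice of $l$.

Let $v:{\rm Spec}\,k[\varepsilon]\to S$ be a tangent vector killed by $\vartheta$, where $\varepsilon^2=0$. Let $\mathcal A_v$ be the corresponding deformation of $A$. By (5), it embeds in $\mathbf P(U)\times{\rm Spec}\,k[\varepsilon]$, and the translations by $J$ are induced by constant projective transformations. The zero section is $\vartheta\circ v$, which is constant. So all the sections in $J$ are constant.

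Let $f$ be a quadratic form over $k$ that vanishes on $A$. Its restriction to $\mathcal A_v$ is $\varepsilon s$ for some $s\in H^0(A,\mathcal L^2)$. This restriction vanishes on the sections in $J$, so $s$ vanishes on $A[l]$. By the claim, $s=0$.

As $l\ge4$, the scheme $A$ is cut out by quadrics, cf. [15, Thm. 10]. Hence $\mathcal A_v\subset A\times{\rm Spec}\,k[\varepsilon]$. By flatness this inclusion is an equality. Thus the Kodaira–Spencer class of $v$ is zero, and $v=0$ by Subsection 4.1. $\square$

## 5. Proof of the Main Theorem

We keep the notation of Section 4. By (3) and (4), we have $\det T_\tau\simeq\delta_\tau^{-\kappa}$ and $\Omega^N_S\simeq\delta^\kappa$. The value of $\kappa$ is given in the following table, which also defines integers $e$, $c$, and $r$.

| case | $\kappa$ | $e$ | $c$ | $r$ |
|---|---|---|---|---|
| (A) | $a+b$ | $p$ | $p$ | $a+b-p-1$ |
| (C) | $b+1$ | $1$ | $1$ | $b-1$ |
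| (D) | $b-1$ | $2$ | $1$ | $b-3$ |

In each case $q=N-te$ and
$$\kappa=c+r+1.\tag{8}$$

**5.1. End of the proof.** By Lemma 2.2 and (4), for each $\tau$ there exist a non-zero subbundle $Y_\tau\subset\Lambda^eT_\tau$ and a surjection
$$\delta_\tau^{-c}\otimes\bigotimes_{j=1}^r{\rm Sym}^{i_j}R_{j,\tau}^\vee\twoheadrightarrow Y_\tau,$$
where $R_{j,\tau}\in\{P_\tau,Q_\tau\}$ and $0\le i_j\le p-1$. In cases (C) and (D) we have added one factor with $i_j=0$. We get a non-zero subbundle
$$Y:=\Omega^N_S\otimes\bigotimes_\tau Y_\tau\subset\Omega^N_S\otimes\Lambda^{te}T_S=\Omega^q_S.$$
By (8), the bundle $Y\otimes\delta^{-1}$ is a quotient of
$$\bigotimes_{j=1}^r\Bigl(\delta\otimes\bigotimes_\tau{\rm Sym}^{i_j}R_{j,\tau}^\vee\Bigr).$$
It is therefore globally generated, cf. Proposition 4.4. A non-zero section of it gives an injection of sheaves
$$\iota:\delta\hookrightarrow\Omega^q_S.$$

Suppose that $\iota(s)$ is closed for every $s\in H^0(S,\delta)$. Fix a non-zero section $s_0$, and let $\eta:=\iota(s_0)$. As $\iota(s)=(s/s_0)\eta$, we get
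$$d(s/s_0)\wedge\eta=0\qquad\text{for all }s\in H^0(S,\delta).$$
By Proposition 4.5, the differentials $d(s/s_0)$ span $\Omega^1_S$ at the generic point. But a non-zero form of degree $q<N$ cannot have zero product with every $1$-form. This contradiction proves Theorem 1.3 (a).

Now let $\mathcal N_H$ be projective. By (a), the differential $E_1^{q,0}\to E_1^{q+1,0}$ is non-zero, so degeneration fails for $S$. A decomposition of the de Rham complex would make Hodge and de Rham cohomology have the same dimension. So no decomposition exists.

Global forms on the generic fibre are closed. Hence a form that is not closed cannot lift to $\mathcal N_H$. The exact sequence
$$0\to H^0(\mathcal N_H,\Omega^q)\otimes k\to H^0(\mathcal N_{H,k},\Omega^q)\to H^1(\mathcal N_H,\Omega^q)[p]\to0$$
gives the remaining assertions of (b). $\square$

**5.2. Examples.** We check that each case of Subsection 1.1 occurs with an arbitrary non-empty set of indefinite places. In particular, each case occurs with $t=1$ and $F\neq\mathbf Q$, and then the models are projective. Let $\xi\in E$ be a unit at $p$ with $\bar\xi=-\xi$. In all cases we scale $\psi$ by an integer prime to $p$ to make it integral.

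For (A), we take a diagonal hermitian form $h$ on $E^{a+b}$ whose entries are units at $p$ with the required signs. We set $\psi:={\rm Tr}_{E/\mathbf Q}(\xi h)$ and $G:=\tilde G$.

For (C) and (D), let $\beta\in O_F$ be a unit at $2$. Let $B:=E\oplus Ej$ be the quaternion algebra with $j^2=\beta$ and $jx=\bar xj$ for $x\in E$. Let $V:=B^b$ and $L:=(O_E\oplus O_Ej)^b$. Let ${\rm pr}:B\to E$ be the projection. We define
$$\text{(C)}\quad h(x,y):=\sum_ix_i\bar y_i,\qquad\psi:={\rm Tr}_{E/\mathbf Q}(\xi\,{\rm pr}\circ h);$$
$$\text{(D)}\quad h(x,y):=\sum_ix_i\xi\bar y_i,\qquad\psi:={\rm Tr}_{E/\mathbf Q}({\rm pr}\circ h).$$
The indefinite places are those with $\tau(\beta)>0$ in case (C), and those with $\tau(\beta)<0$ in case (D).

Let $G$ be generated by the identity component of the group of $B$-linear isometries of $h$ and by the torus of those $x\in E^\times$ with $x\bar x\in\mathbf Q^\times$. The complex structure is taken in the isometry group at the indefinite places and in $E\otimes\mathbf R$ at the others.

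If we write $x_i=v_i+w_ij$, then the $j$-component of $h$ is a unit multiple of $\sum_i(v_iw_i'-w_iv_i')$ in case (C). In case (D) it is a unit multiple of the polar form of the split quadratic form $\sum_iv_iw_i$. Thus property 1.1 (ii) holds, and we have a standard situation.
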